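\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Id}{\operatorname{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ent}{\operatorname{ent}}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\pp}{\mathsf p}

\title[Stationary Determinantal Point Processes]
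{Stationary Determinantal Point Processes:
Process-Level Large Deviations and Specific Relative Entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We prove a process-level large deviations principle for every stationary determinantal point process with a Hermitian kernel, on a lattice, in Euclidean space, or in a strip. The rate function is the specific relative entropy with respect to the process. We show that the limit defining it exists for every stationary law and vanishes only at the process itself. No decay, smoothness or spectral gap is assumed, so the result covers the Hardy--Szeg\H{o} zeros, the sine and Ginibre processes, and the uniform spanning forest. It yields large deviations and a variational formula for nonlinear local observables, and it identifies the Hardy--Szeg\H{o} process conditioned on an atypical window count. The proof combines a sharp trace-norm comparison of exponential moments, a regularization of the Janossy densities, and an entropy estimate for small eigenvalues.
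\end{abstract}

\maketitle

\section{Introduction and main results}
\label{sec:intro}

\noindent\textbf{From window counts to the whole configuration.}
The Hardy--Szeg\H{o} zero process of Peres and Vir\'ag~\cite{PV} is, in upper-half-plane coordinates, the determinantal process with kernel
\[
K_{\mathbb H}(z,w)=-\frac{1}{\pi(z-\overline w)^2}.
\]
Ai, Fang and Hou~\cite{AFH1} recently found the large deviations of the number \(N_a(L)\) of its points in \([0,L]\times[1,a]\). Their analysis starts from the fact that \(\E e^{\theta N_a(L)}\) is a Fredholm determinant. Such a formula is special to linear statistics. There is none for the number of isolated points, the number of long gaps, or the area covered by disks centered at the points. Nor does the rate function of a count say how the points are arranged when the count is atypical.

Both issues are settled by a large deviations principle at process level, in the sense of Donsker and Varadhan~\cite{DV83}, which assigns an exponential cost to every possible local behavior. We prove this principle for all stationary determinantal processes with Hermitian kernels.

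\medskip

\noindent\textbf{Stationary determinantal processes.}
Let \(d\ge1\), let \(W\) be a standard Borel space with a \(\sigma\)-finite measure, and let \(\mu\) be the product of counting measure and this measure on \(E:=\Z^d\times W\). A set \(A\subset\Z^d\) is identified with \(A\times W\), and \(|A|\) is its number of sites. The sets \(\{u\}\times W\) are called cells. A configuration \(\omega\) is a counting measure on \(E\) that is finite on each cell. We write \(\omega_A\) for its restriction to \(A\), \(|\omega_A|\) for the number of points there, and \(\tau_u\) for the shift by \(u\in\Z^d\). Our only assumption is the following.

\begin{enumerate}[label=\textup{(H)}]
\item The operator \(K\) on \(L^2(E,\mu)\) satisfies \(0\le K\le\Id\), its compression \(K_A\) to each finite \(A\subset\Z^d\) is trace class, and the law \(P\) of the determinantal process with kernel \(K\) is invariant under the shifts \(\tau_u\).
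\end{enumerate}

With \(W=[0,1)^d\), this includes all stationary Hermitian determinantal processes on \(\R^d\), such as the sine and Ginibre processes. Finite sets \(W\) give lattice models, such as the uniform spanning forest of \(\Z^d\). The choice \(d=1\), \(W=[0,1)\times I\) gives the Hardy--Szeg\H{o} zeros with heights in \(I=[1,a]\) or \(I=[1,\infty)\).

\medskip

\noindent\textbf{Empirical fields.}
A measurable function \(f\) of \(\omega\) is \emph{local} if it depends only on \(\omega_A\) for some finite \(A\). It is \emph{tame} if in addition \(|f|\le c(1+|\omega_A|)\) for some \(c\). Let \(\cP\) be the set of shift-invariant laws with finite expected number of points per cell. We give \(\cP\) the topology and the \(\sigma\)-field generated by the maps \(Q\mapsto Q(f):=\int f\dd Q\), with \(f\) tame. Put \(B_n:=\{0,\dots,n-1\}^d\), and let \(\omega^{(n)}\) be the periodic extension of \(\omega_{B_n}\). The empirical field is
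\[
\cR_n:=\frac1{n^d}\sum_{u\in B_n}\delta_{\tau_u\omega^{(n)}}\in\cP .
\]
Finally, \(Q_A\) is the law of \(\omega_A\) under \(Q\), and \(H(\cdot\,|\,\cdot)\) denotes relative entropy.

\subsection{Main results}

The first theorem constructs the rate function.

\begin{theorem}[Specific relative entropy]
\label{thm:entropy}
Assume \textup{(H)}. For every \(Q\in\cP\), the limit
\[
h(Q|P):=\lim_{n\to\infty}\frac1{n^d}H(Q_{B_n}|P_{B_n})
\]
exists in \([0,\infty]\). The function \(h(\cdot|P)\) is affine, has compact sublevel sets, and vanishes only at \(P\).
\end{theorem}

\begin{theorem}[Process-level large deviations principle]
\label{thm:ldp}
Assume \textup{(H)}. Under \(P\), the empirical fields \(\cR_n\) satisfy a large deviations principle \textup{(LDP)} on \(\cP\) with speed \(n^d\) and good rate function \(h(\cdot|P)\). Explicitly, for every measurable \(\Gamma\subset\cP\),
\[
\begin{aligned}
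-\inf_{Q\in\Gamma^\circ}h(Q|P)
&\le\liminf_{n\to\infty}\frac1{n^d}\log P(\cR_n\in\Gamma)\\
&\le\limsup_{n\to\infty}\frac1{n^d}\log P(\cR_n\in\Gamma)
\le-\inf_{Q\in\overline\Gamma}h(Q|P).
\end{aligned}
\]
\end{theorem}

Projection kernels are allowed, and so are kernels with arbitrarily slow decay. Hermitian symmetry is used throughout, and we make no claim without it.

One ingredient is a nonasymptotic inequality that needs no stationarity. Call a measurable function \(G\) of finite configurations \emph{\(b\)-Lipschitz} if adding one point changes it by at most \(b\). Write \(\E^K\) for expectation under the determinantal process with kernel \(K\).

\begin{theorem}[Trace-norm comparison]
\label{thm:comparison}
Let \(K\) and \(K'\) be positive trace-class contractions on \(L^2\) of a \(\sigma\)-finite standard Borel space. For every \(b\)-Lipschitz \(G\),
\[
\bigl|\log\E^Ke^G-\log\E^{K'}e^G\bigr|\le(e^b-1)\,\|K-K'\|_1 .
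\]
The constant \(e^b-1\) is optimal for each \(b\).
\end{theorem}

It follows that the large deviations are insensitive to boundary conditions and to other small changes of the kernel.

\begin{corollary}
\label{cor:universality}
Assume \textup{(H)}, and let \(K_n\) be positive trace-class contractions on \(L^2(B_n,\mu)\) with \(\|K_n-K_{B_n}\|_1=o(n^d)\). Then the empirical fields of the determinantal processes with kernels \(K_n\) satisfy the LDP of Theorem~\ref{thm:ldp}, with the same rate function.
\end{corollary}

The next statement applies in particular to the three nonlinear observables mentioned at the start, taken at a fixed length scale.

\begin{corollary}
\label{cor:observables}
Assume \textup{(H)}, and let \(f\) be tame. Then \(n^{-d}\sum_{u\in B_n}f\circ\tau_u\) satisfies an LDP with speed \(n^d\) and good convex rate function
\[
J_f(x):=\inf\{h(Q|P):Q\in\cP,\ Q(f)=x\},
\]
which vanishes only at \(P(f)\). Moreover,
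\[
\lim_{n\to\infty}\frac1{n^d}\log\E_P\exp\Bigl(\sum_{u\in B_n}f\circ\tau_u\Bigr)
=\sup_{Q\in\cP}\{Q(f)-h(Q|P)\}.
\]
\end{corollary}

\subsection{An explicit example: Hardy--Szeg\H{o} zeros}

Fix \(a>1\), let \(P\) be the law of the Hardy--Szeg\H{o} zeros in \(\R\times[1,a]\), and put \(r_a(\xi):=e^{-2\xi}-e^{-2a\xi}\). By \cite[Theorems~1.1 and~1.2]{AFH1},
\[
\Lambda_a(\theta):=\lim_{L\to\infty}\frac1L\log\E e^{\theta N_a(L)}
=\frac1{2\pi}\int_0^\infty\log\bigl(1+(e^\theta-1)r_a(\xi)\bigr)\dd\xi ,
\]
and \(N_a(L)/L\) satisfies an LDP whose rate function is the Legendre transform \(J_a\) of \(\Lambda_a\). The derivative \(\Lambda_a'\) is an increasing bijection from \(\R\) onto \((0,\infty)\), and \(\lambda_a:=\Lambda_a'(0)\) is the mean density. We can now say how the cost \(J_a(x)\) is paid. Let \(P^\theta\) be the determinantal process on the strip with kernel
\begin{equation}
\label{eq:tilted-kernel}
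K^\theta(z,w):=\frac1\pi\int_0^\infty
\frac{e^\theta\,\xi\,e^{i\xi(z-\overline w)}}{1+(e^\theta-1)r_a(\xi)}\dd\xi .
\end{equation}

\begin{corollary}
\label{cor:conditioning}
Let \(x>0\), and let \(\theta\) solve \(\Lambda_a'(\theta)=x\). Every \(Q\in\cP\) with \(x\) points per unit length satisfies
\[
h(Q|P)=J_a(x)+h(Q|P^\theta),
\]
and \(P^\theta\) is the unique minimizer of \(h(\cdot|P)\) among such laws. If \(x>\lambda_a\) and \(U\) is a measurable neighborhood of \(P^\theta\), then
\[
\limsup_{n\to\infty}\frac1n\log P\bigl(\cR_n\notin U\bigm|N_a(n)\ge xn\bigr)<0 .
\]
For \(x<\lambda_a\), the same holds conditionally on \(N_a(n)\le xn\).
\end{corollary}

\begin{example}
\label{ex:disk}
Consider the original disk model \(\sum_{k\ge0}\xi_kz^k\), with independent standard complex Gaussian coefficients. Write its zeros in the annulus \(e^{-2\pi a/n}\le|z|\le e^{-2\pi/n}\) as \(z=e^{2\pi iw/n}\), with \(w\in[0,n)\times[1,a]\). The empirical field of the points \(w\) satisfies the LDP with speed \(n\) and rate function \(h(\cdot|P)\). This is verified in Section~\ref{sec:consequences}.
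\end{example}

\subsection{Background, related work, and proof strategy}

Process-level large deviations are classical for Markov processes~\cite{DV83}, for stationary Gaussian sequences~\cite{DV85}, and for Gibbs fields and Poisson processes~\cite{FO,Olla,Georgii93,GZ}. The theory for random fields relies on a summable interaction or on two-sided decoupling bounds, as in~\cite{Pfister}. A general determinantal process has neither. For the sine and Ginibre processes, the configuration outside a ball even determines the number of points inside~\cite{Ghosh,GP}. Gibbs properties of determinantal processes have been established under additional assumptions on the kernel in~\cite{ST2,GY,Yoo}.

For counts, large deviations follow from Szeg\H{o}-type theorems; see~\cite{ST2,FL} and, for Hardy--Szeg\H{o} windows, \cite{AFH1,AFH2,Chen}. The paper~\cite{AFH2} also describes the zeros conditioned on a count of vanishing density. Macroscopic empirical measures on complex manifolds are treated in~\cite{Berman,Eum}. Pemantle and Peres~\cite{PP} proved concentration inequalities for Lipschitz functionals, which give exponential upper bounds but no rates. The closest process-level result is that of Lebl\'e and Serfaty~\cite{LS} for finite log and Riesz gases, which include the GUE and the finite Ginibre ensemble. Their rate function involves a renormalized energy, and their proof uses the electrostatic form of the interaction. For one-dimensional log gases, its minimizer is unique by~\cite{EHL}. To our knowledge, neither Theorem~\ref{thm:entropy} nor Theorem~\ref{thm:ldp} was known for general kernels, even on \(\Z\).

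Theorem~\ref{thm:comparison} rests on the Bernoulli mixture representation of~\cite{HKPV} and on Lyons's stochastic domination theorem~\cite{Lyons}. Continuity of determinantal measures in the kernel, for the \(\bar d\)-distance, was used by Lyons and Steif~\cite{LySt} and by Lyons and Thom~\cite{LT} to approximate them by finitely dependent processes. We need such an approximation on the exponential scale.

The proof of the main theorems has two stages. First we thin the process slightly and add a sparse Poisson process. The logarithm of the resulting density is almost additive over large blocks, so the LDP for the Poisson process can be transferred to it. The regularization is monotone and changes exponential moments very little. This gives an LDP for \(P\), whose rate function \(I\) is an increasing limit.

The second stage shows that \(I=h(\cdot|P)\). Here the regularization and the infinite-volume limit must be interchanged, and this requires uniform integrability of the logarithms of small eigenvalues. For compressions of a fixed positive operator, such control comes from subadditivity of determinants, as in~\cite{LiThom}. That argument handles points that are too crowded. It fails for gaps, because the relevant operator in a block is not a compression of the one in a larger box. We show that the discrepancy is a sum over points of terms determined by half-spaces, and we bound this sum using the finite entropy of \(Q\).

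\medskip

\noindent\textbf{Organization.}
Section~\ref{sec:prelim} normalizes the kernel and collects facts about the Poisson process and block decompositions. Theorem~\ref{thm:comparison} is proved in Section~\ref{sec:comparison}. Section~\ref{sec:ldp} establishes the LDP with rate function \(I\), and Section~\ref{sec:identification} identifies \(I\), completing Theorems~\ref{thm:entropy} and~\ref{thm:ldp} and Corollary~\ref{cor:universality}. The remaining consequences are derived in Section~\ref{sec:consequences}.

\section{Normalization, Poisson reference, and block decomposition}
\label{sec:prelim}

In this section we put the kernel in a convenient form, recall the LDP for the Poisson process, and show that \(K\) is close in trace norm to a block-diagonal kernel. Inner products are linear in the second variable, and \(vv^*\) is the operator \(f\mapsto\langle v,f\rangle v\).

\subsection{Normalization of the kernel}

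We may assume that \(\mu\) has no atoms. Indeed, replace \(W\) by \(W\times[0,1]\) and let all kernels ignore the new coordinate. This preserves trace norms and attaches independent uniform marks to the points. Forgetting the marks is a continuous map that sends empirical fields to empirical fields. It does not increase \(H(Q_A|P_A)\), and it preserves this quantity when \(Q\) is independently marked. Hence Theorems~\ref{thm:entropy} and~\ref{thm:ldp} and Corollary~\ref{cor:universality} descend from the marked process by the contraction principle.

Next, take the intensity measure \(K(x,x)\mu(\mathrm dx)\) as reference measure, and divide the kernel by \(\sqrt{K(x,x)K(y,y)}\). This does not change \(P\). We may therefore assume that
\[
K(x,x)=1,\qquad \mu(A)=\tr K_A=\rho|A|,
\]
where \(\rho\) is the expected number of points per cell. Since \(\one_AK^{1/2}\) is Hilbert--Schmidt for finite \(A\), there are unit vectors \(k_x\in L^2(E,\mu)\), measurable in \(x\), such that
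\begin{equation}
\label{eq:features}
(K^{1/2}f)(x)=\langle k_x,f\rangle\quad\text{a.e.},\qquad K(x,y)=\langle k_x,k_y\rangle .
\end{equation}

Let \(\Pi\) be the Poisson process with intensity \(\mu\). For a trace-class operator \(X\) on \(L^2(A)\), define its kernel, including the diagonal, by a singular value expansion, and put \(X[\omega]:=(X(x,y))_{x,y\in\omega}\). Up to \(\Pi\)-null sets, \(X\mapsto X[\omega]\) is linear and preserves positivity. We use the Janossy formula (see \cite{ST1}): if \(K'\ge0\) is trace class on \(L^2(A)\) and \(\|K'\|<1\), then the determinantal process with kernel \(K'\) has \(\Pi_A\)-density
\begin{equation}
\label{eq:janossy}
e^{\rho|A|}\det(\Id-K')\,\det\Bigl(\bigl(K'(\Id-K')^{-1}\bigr)[\omega]\Bigr).
\end{equation}

\subsection{The Poisson reference field}

Let \(\cF\) be the class of functions
\[
F(Q)=g\bigl(Q(f_1),\dots,Q(f_k)\bigr),
\]
with \(g\) bounded and Lipschitz and \(f_1,\dots,f_k\) bounded and local. Let \(\cF^*\) be the larger class in which the \(f_j\) may be tame. For \(F\in\cF\), the function \(\omega_{B_n}\mapsto n^dF(\cR_n)\) is \(b\)-Lipschitz with \(b\) independent of \(n\).

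Under \(\Pi\) the cells are independent and identically distributed. The following is therefore the process-level LDP for product measures, in Laplace form.

\begin{theorem}[{\cite{Georgii93}, \cite[Chapter~15]{GeorgiiBook}}]
\label{thm:poisson}
For every shift-invariant \(Q\),
\[
\ent(Q):=\lim_{n\to\infty}n^{-d}H(Q_{B_n}|\Pi_{B_n})=\sup_n n^{-d}H(Q_{B_n}|\Pi_{B_n}).
\]
The sublevel sets of \(\ent\) are compact in the topology generated by bounded local functions, and for every \(F\in\cF\),
\[
\lim_{n\to\infty}n^{-d}\log\E_\Pi e^{n^dF(\cR_n)}=\sup_Q\{F(Q)-\ent(Q)\}.
\]
\end{theorem}

We shall often use the entropy inequality
\begin{equation}
\label{eq:entropy-inequality}
\E_\nu Y\le\lambda^{-1}\bigl(H(\nu|\nu')+\log\E_{\nu'}e^{\lambda Y}\bigr),\qquad Y\ge0,\ \lambda>0 .
\end{equation}
A family of functions \(Y_{n,\ell}\ge0\) of \(\omega_{B_n}\) is called \emph{negligible} if
\[
\lim_{\ell\to\infty}\limsup_{n\to\infty}n^{-d}\log\E_\Pi e^{\lambda Y_{n,\ell}}=0
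\qquad\text{for every }\lambda>0 .
\]
By the Cauchy--Schwarz inequality, a sum of two negligible families is negligible.

For \(M\ge1\), put
\[
\chi_M:=|\omega_{\{0\}}|\,\one\{|\omega_{\{0\}}|>M\},\qquad
\Theta_{n,M}:=\sum_{u\in B_n}\chi_M\circ\tau_u .
\]
For a tame \(f\) depending on \(\omega_A\), let \(f^M\) equal \(f\) if each cell of \(A\) has at most \(M\) points, and \(0\) otherwise. Then \(f^M\) is bounded and local.

\begin{lemma}
\label{lem:truncation}
The family \(\Theta_{n,M}\) is negligible as \(M\to\infty\). For tame \(f\), we have \(n^d\cR_n(|f-f^M|)\le C_f\Theta_{n,M}\), and \(Q(f^M)\to Q(f)\) uniformly on sublevel sets of \(\ent\). These sets are compact subsets of \(\cP\).
\end{lemma}

\begin{proof}
We have \(\E_\Pi e^{\lambda\Theta_{n,M}}=(\E_\Pi e^{\lambda\chi_M})^{n^d}\), and \(\E_\Pi e^{\lambda\chi_M}\to1\) by dominated convergence. If some cell of \(A\) has more than \(M\) points, then \(1+|\omega_A|\) is at most \(1+|A|\) times the largest cell count. Thus \(|f-f^M|\le C\sum_{u\in A}\chi_M\circ\tau_u\), which gives the bound for \(\cR_n\). By \eqref{eq:entropy-inequality},
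\[
Q(\chi_M)\le\lambda^{-1}\bigl(\ent(Q)+\log\E_\Pi e^{\lambda\chi_M}\bigr).
\]
This proves the uniform convergence. It also shows that the sublevel sets lie in \(\cP\), and that bounded and tame functions generate the same topology on them.
\end{proof}

\subsection{Block decomposition in trace norm}

An \emph{\(\ell\)-partition} of \(B_n\) is the partition \(\cA\) induced by some translate of the tiling of \(\Z^d\) by cubes of side \(\ell\). We write \(K^\cA:=\bigoplus_{A\in\cA}K_A\). Under the corresponding determinantal process, the blocks are independent with laws \(P_A\).

\begin{lemma}
\label{lem:blocks}
There are numbers \(\eta(\ell)\to0\) such that \(\|K_{B_n}-K^\cA\|_1\le\eta(\ell)n^d\) for all \(n\ge\ell\) and all \(\ell\)-partitions \(\cA\) of \(B_n\).
\end{lemma}

\begin{proof}
The law \(P\) determines \(|K(x,y)|^2\) through its pair correlation, and the nonzero spectrum of \(K_{\{u\}}\) through the distribution of a cell count. So both are shift invariant. Put \(\kappa_v:=\|\one_{\{0\}}K\one_{\{v\}}\|_{\mathrm{HS}}^2\). Then \(\sum_v\kappa_v\le\rho\), because \(K^2\le K\). At most \(n^d\min\{1,2|v|_1/\ell\}\) sites \(u\) have \(u\) and \(u+v\) in different blocks. Hence
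\[
\|K_{B_n}-K^\cA\|_{\mathrm{HS}}^2\le n^d\beta_\ell,\qquad
\beta_\ell:=\sum_v\kappa_v\min\{1,2|v|_1/\ell\}\longrightarrow0 .
\]
Let \(\pp\) be the direct sum, over \(u\in B_n\), of the projections onto the top \(N\) eigenvectors of \(K_{\{u\}}\). Let \(\vartheta_N\) be the sum of the other eigenvalues in one cell, so that \(\vartheta_N\to0\). For \(X=K_{B_n}\) and for \(X=K^\cA\),
\[
\|X-\pp X\pp\|_1\le2\|(\Id-\pp)X^{1/2}\|_{\mathrm{HS}}\|X^{1/2}\|_{\mathrm{HS}}=2n^d\sqrt{\rho\vartheta_N}.
\]
The operator \(\pp(K_{B_n}-K^\cA)\pp\) has rank at most \(Nn^d\), so its trace norm is at most \(n^d\sqrt{N\beta_\ell}\). Take \(\eta(\ell):=\inf_N\bigl(4\sqrt{\rho\vartheta_N}+\sqrt{N\beta_\ell}\bigr)\).
\end{proof}

\section{Trace-norm comparison of exponential moments}
\label{sec:comparison}

Here we prove Theorem~\ref{thm:comparison}. The main point is a bound on the derivative of \(\E^Ke^G\) in a rank-one direction, which reduces to an inequality for \(2\times2\) matrices. The normalization of Section~\ref{sec:prelim} is not used.

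\subsection{Rank-one derivatives}

Let the ground set be finite, let \(G\) be \(b\)-Lipschitz, and put \(\kappa:=e^b\). By inclusion--exclusion, \(\Phi(K):=\E^Ke^G\) is a real linear combination of the principal minors of \(K\). This extends \(\Phi\) to a polynomial on all Hermitian matrices, affine along every rank-one direction. Let \(\partial_v\Phi\) be its derivative in the direction \(vv^*\).

Lyons's domination theorem \cite[Theorem~6.2]{Lyons}, together with Strassen's theorem, states that the determinantal samples of two projections \(\pp_1\le\pp_2\) can be coupled so that the first is contained in the second. If the ranks differ by one, the samples differ by exactly one point. In that case
\begin{equation}
\label{eq:one-point}
\kappa^{-1}\Phi(\pp_1)\le\Phi(\pp_2)\le\kappa\,\Phi(\pp_1).
\end{equation}

\begin{lemma}
\label{lem:rank-one}
If \(0\le K\le\Id\) and \(\|v\|=1\), then \(|\partial_v\Phi(K)|\le(\kappa-1)\Phi(K)\).
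\end{lemma}

\begin{proof}
Write \(K=\sum_j\lambda_je_je_j^*\) in an orthonormal eigenbasis, and let \(\pp:=\sum_jI_je_je_j^*\), where the \(I_j\) are independent Bernoulli variables with means \(\lambda_j\). Since \(\Phi\) is affine along each \(e_je_j^*\), we have \(\Phi(K+X)=\E\,\Phi(\pp+X)\) for every Hermitian \(X\). It therefore suffices to treat a projection \(K=\pp\). If \(\pp=0\) or \(\pp=\Id\), the claim follows from \eqref{eq:one-point}.

Otherwise, choose unit vectors \(u\in\operatorname{ran}\pp\) and \(w\in\ker\pp\) whose span contains \(v\), and set \(\pp_0:=\pp-uu^*\). For Hermitian \(X\) acting on this plane, expansion of the minors gives
\[
\Phi(\pp_0+X)=\alpha+\tr(CX)+c\det X ,
\]
where \(\alpha=\Phi(\pp_0)\), \(C\) is a Hermitian \(2\times2\) matrix, \(c\in\R\), and the determinant is taken on the plane. Put
\[
M:=\alpha\Id+C,\qquad m:=\Phi(\pp)=\langle u,Mu\rangle,\qquad
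z:=\langle u,Mw\rangle,\qquad\beta:=\Phi(\pp+ww^*).
\]
The gradient at \(X=uu^*\) is \(C+c\,ww^*\). Thus, in the basis \((u,w)\),
\[
\partial_v\Phi(\pp)=\langle v,\Delta v\rangle,\qquad
\Delta=\begin{pmatrix}m-\alpha&z\\ \overline z&\beta-m\end{pmatrix}.
\]

Let \(m_1\le m_2\) be the eigenvalues of \(M\). Then \(m_1\le m\le m_2\) and
\[
|z|^2=(m_2-m)(m-m_1).
\]
For each unit vector \(e\) in the plane, \(\langle e,Me\rangle=\Phi(\pp_0+ee^*)\). Hence \eqref{eq:one-point} shows that both \(\gamma=\alpha\) and \(\gamma=\beta\) satisfy \(\kappa^{-1}m_2\le\gamma\le\kappa m_1\). Since \(\kappa+\kappa^{-1}\ge2\), this gives
\[
(\kappa-2)m+\gamma\ge\kappa^{-1}(m_2-m),\qquad
\kappa m-\gamma\ge\kappa(m-m_1).
\]
Each of the matrices \((\kappa-1)m\Id\pm\Delta\) has one diagonal entry of each of these two types. Their diagonal entries are thus nonnegative, with product at least \(|z|^2\). So both matrices are positive semidefinite, and \(\|\Delta\|\le(\kappa-1)m\).
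\end{proof}

\subsection{Proof of the comparison theorem}

\begin{proof}[Proof of Theorem~\ref{thm:comparison}]
On a finite ground set, write \(K'-K=\sum_jt_jv_jv_j^*\), with unit vectors \(v_j\) and \(\sum_j|t_j|=\|K-K'\|_1\). By Lemma~\ref{lem:rank-one}, the derivative of \(\log\Phi\) along the segment from \(K\) to \(K'\) is at most \((\kappa-1)\sum_j|t_j|\) in absolute value. This proves the finite case.

In general, M\"obius inversion gives
\[
\E^Ke^G=\sum_{k\ge0}\frac1{k!}\int g_k(x)\det\bigl(K(x_i,x_j)\bigr)_{i,j\le k}\dd\mu^{\otimes k}(x),
\]
where
\[
g_k(x):=\sum_{S\subset\{1,\dots,k\}}(-1)^{k-|S|}e^{G(x_S)},\qquad
|g_k|\le e^{G(\varnothing)}(1+\kappa)^k .
\]
The \(k\)th term is the trace of the exterior power \(\bigwedge^kK\) against multiplication by \(g_k\). As \(\bigwedge^kK\) is trace-norm continuous in \(K\) and \(\|\bigwedge^kK\|_1\le\|K\|_1^k/k!\), the map \(K\mapsto\E^Ke^G\) is trace-norm continuous.

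We may therefore replace \(K\) and \(K'\) by their compressions to the span of the indicators of finitely many disjoint sets of finite positive measure. The resulting processes first select some of these sets by a finite determinantal measure. They then place one independent point in each selected set, according to normalized \(\mu\). Averaging \(e^G\) over the positions gives \(e^{\widetilde G}\) with \(\widetilde G\) again \(b\)-Lipschitz, so the finite case applies.

For optimality, take \(K'=0\), \(K=t\,vv^*\) and \(G=b|\omega|\). The left side is \(\log(1+(e^b-1)t)\), and we let \(t\downarrow0\).
\end{proof}

\begin{remark}
Letting \(b\downarrow0\) gives \(|\E^KG-\E^{K'}G|\le\|K-K'\|_1\) for \(1\)-Lipschitz \(G\). On a finite set, Kantorovich duality then provides a coupling of the two samples whose symmetric difference has expected size at most \(\|K-K'\|_1\).
\end{remark}

\section{Regularized determinants and large deviations}
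\label{sec:ldp}

We now regularize the density of \(P_A\), prove a Laplace principle for the regularized densities, and pass to the limit. The outcome is an LDP with a rate function \(I\), which is identified in the next section.

\subsection{A two-parameter family of determinants}

Let \(A\) be finite, \(0\le r<1\), and \(0\le\eps\le1\). The operator \(L_A:=K_A(\Id-rK_A)^{-1}\) has kernel
\[
L_A(x,y)=\bigl\langle k_x,(\Id-rK^{1/2}\one_AK^{1/2})^{-1}k_y\bigr\rangle .
\]
This kernel and \(\det(\Id-rK_A)\) are combined in
\begin{equation}
\label{eq:D}
D_A(r,\eps):=\det(\Id-rK_A)\,\det\bigl(\eps\Id+L_A[\omega_A]\bigr),
\end{equation}
which is a function of \(\omega_A\). Note that
\begin{equation}
\label{eq:L-bounds}
K[\omega_A]\le L_A[\omega_A]\le(1-r)^{-1}K[\omega_A].
\end{equation}
For \(\eps>0\) and a finite configuration \(\zeta\), put
\[
T_\zeta:=\eps^{-1}\sum_{x\in\zeta}k_xk_x^*,\qquad
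S^\zeta:=K^{1/2}(\Id+T_\zeta)^{-1}K^{1/2},
\]
so that \(0\le S^\zeta\le K\). This is the familiar covariance of a Gaussian field after noisy observations at the points of \(\zeta\). Let \(S_A\) be the compression of \(S^{\omega_A}\) to \(L^2(A)\). Two applications of Sylvester's identity give
\begin{equation}
\label{eq:D-factor}
\begin{aligned}
D_A(r,\eps)&=\eps^{|\omega_A|}\det\bigl(\Id-rK^{1/2}\one_AK^{1/2}+T_{\omega_A}\bigr)\\
&=D_A(0,\eps)\det(\Id-rS_A).
\end{aligned}
\end{equation}
Thus \(D_A\) is nondecreasing in \(\eps\) and nonincreasing in \(r\). We define \(D_A(1,\eps)\) as the limit when \(r\uparrow1\). By Hadamard's inequality,
\[
D_A(1,0)\le D_A(0,0)=\det K[\omega_A]\le1 .
\]

Expanding \eqref{eq:D} in \(\eps\) yields
\begin{equation}
\label{eq:sprinkle}
D_A(r,\eps)(\omega)=\sum_{\zeta\subset\omega}\eps^{|\omega\setminus\zeta|}D_A(r,0)(\zeta).
\end{equation}
By \eqref{eq:janossy}, for \(0<r<1\) the function \(e^{\rho|A|}r^{|\omega_A|}D_A(r,0)\) is the density of \(P_A\) thinned with retention probability \(r\). Hence all the functions \(D_A(r,\eps)\) are determined by \(P\), and are covariant under shifts up to \(\Pi\)-null sets.

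\begin{lemma}
\label{lem:sandwich}
The \(\Pi_A\)-density of \(P_A\) is \(e^{\rho|A|}D_A(1,0)\). If \(G\) is a \(b\)-Lipschitz function of \(\omega_A\), then
\[
\E_Pe^G\le e^{\rho|A|}\,\E_\Pi\bigl[e^GD_A(r,\eps)\bigr]
\le\exp\bigl(e^b(1-r+\eps)\rho|A|\bigr)\,\E_Pe^G .
\]
\end{lemma}

\begin{proof}
For \(r<1\), let \(K':=K_A(\Id+(1-r)K_A)^{-1}\). Then \(\|K'\|<1\) and \(K'(\Id-K')^{-1}=L_A\), so \eqref{eq:janossy} gives
\[
e^{\rho|A|}\,\E_\Pi\bigl[e^GD_A(r,0)\bigr]=\det\bigl(\Id+(1-r)K_A\bigr)\,\E^{K'}e^G .
\]
Both \(\log\det(\Id+(1-r)K_A)\) and \(\|K_A-K'\|_1\) lie in \([0,(1-r)\rho|A|]\). Theorem~\ref{thm:comparison} now gives the upper bound for \(\eps=0\). Letting \(r\uparrow1\), with \(G\) an arbitrary bounded function, identifies the density. The lower bound follows by monotonicity of \(D_A\).

Finally, insert \eqref{eq:sprinkle} and use \(e^{G(\omega)}\le e^{G(\zeta)}e^{b|\omega\setminus\zeta|}\). Integrating out \(\omega\setminus\zeta\) shows that passing from \(0\) to \(\eps\) costs at most a factor
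\[
\sum_{k\ge0}\frac{(\eps e^b\rho|A|)^k}{k!}=\exp(\eps e^b\rho|A|).\qedhere
\]
\end{proof}

\subsection{Almost additivity}

In this subsection and the next, \(r\in[0,1)\) and \(\eps\in(0,1]\) are fixed, and constants may depend on them. Put \(\varphi_A:=\log D_A(r,\eps)\). By \eqref{eq:L-bounds}, adding a point multiplies \(\det(\eps\Id+L_A[\omega])\) by a Schur complement that lies in \([\eps,\eps+(1-r)^{-1}]\). In particular,
\begin{equation}
\label{eq:phi-bound}
|\varphi_A|\le C(|A|+|\omega_A|).
\end{equation}

\begin{lemma}
\label{lem:additivity}
There are bounded local functions \(f_\ell\) such that the family \(|\varphi_{B_n}-n^d\cR_n(f_\ell)|\) is negligible.
\end{lemma}

\begin{proof}
Let \(\cA\) be an \(\ell\)-partition of \(B_n\). Put \(L:=L_{B_n}\), \(L':=\bigoplus_{A\in\cA}L_A\), and \(X:=|L-L'|\). The identity
\[
L-L'=(\Id-rK_{B_n})^{-1}(K_{B_n}-K^\cA)(\Id-rK^\cA)^{-1}
\]
and Lemma~\ref{lem:blocks} give \(\tr X\le C\eta(\ell)n^d\). Likewise,
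\[
\bigl|\log\det(\Id-rK_{B_n})-\log\det(\Id-rK^\cA)\bigr|\le C\eta(\ell)n^d .
\]

Let \(\zeta\) consist of the points \(x\in\omega_{B_n}\) with \(X(x,x)\le1\). Since \(-X[\zeta]\le L[\zeta]-L'[\zeta]\le X[\zeta]\) almost surely,
\[
\bigl|\log\det(\eps\Id+L[\zeta])-\log\det(\eps\Id+L'[\zeta])\bigr|\le\eps^{-1}\sum_{x\in\zeta}X(x,x).
\]
Restoring each of the other points changes either logarithm by at most \(C\). Therefore
\[
Y_\cA:=\Bigl|\varphi_{B_n}-\sum_{A\in\cA}\varphi_A\Bigr|
\le C\eta(\ell)n^d+C\sum_{x\in\omega_{B_n}}\min\{1,X(x,x)\}.
\]
The exponential formula for the Poisson process gives
\[
\log\E_\Pi e^{\lambda Y_\cA}\le C\lambda\eta(\ell)n^d+(e^{C\lambda}-1)\tr X\le C_\lambda\eta(\ell)n^d .
\]
By Jensen's inequality, the average of \(Y_\cA\) over the \(\ell^d\) translates of the tiling is negligible.

The corresponding average of \(\sum_{A\in\cA}\varphi_A\) and the quantity \(n^d\cR_n(\ell^{-d}\varphi_{B_\ell})\) contain the same terms from cubes lying inside \(B_n\). By \eqref{eq:phi-bound}, they differ by at most \(C_\ell(n^{d-1}+|\omega_{\partial}|)\), where \(\partial\) is the layer of \(B_n\) within distance \(\ell\) of its complement. The logarithmic exponential moments of this error are \(O(n^{d-1})\), so it is negligible.

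Finally, \(\varphi_{B_\ell}\) is tame. By Lemma~\ref{lem:truncation}, we can choose a truncation \(f_\ell\) of \(\ell^{-d}\varphi_{B_\ell}\) such that
\[
\limsup_{n\to\infty}n^{-d}\log\E_\Pi\exp\bigl(\ell\,n^d\cR_n(|f_\ell-\ell^{-d}\varphi_{B_\ell}|)\bigr)\le1/\ell .
\]
This last error is then negligible as well.
\end{proof}

\subsection{The regularized Laplace principle}

\begin{proposition}
\label{prop:regularized}
If \(\ent(Q)<\infty\), the finite limit
\[
e_{r,\eps}(Q):=\lim_{n\to\infty}n^{-d}\,\E_Q\log D_{B_n}(r,\eps)
\]
exists. Put \(I_{r,\eps}:=\ent-\rho-e_{r,\eps}\), with \(I_{r,\eps}=\infty\) where \(\ent=\infty\). Then \(I_{r,\eps}\ge\frac12\ent-C\), the sublevel sets of \(I_{r,\eps}\) are compact, and for \(F\in\cF\),
\[
\rho+\lim_{n\to\infty}n^{-d}\log\E_\Pi\bigl[e^{n^dF(\cR_n)}D_{B_n}(r,\eps)\bigr]=\sup_{\cP}(F-I_{r,\eps}).
\]
\end{proposition}

\begin{proof}
Let \(Y:=|\varphi_{B_n}-n^d\cR_n(f_\ell)|\), and put
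\[
c_\ell(\lambda):=\limsup_nn^{-d}\log\E_\Pi e^{\lambda Y},
\]
so that \(c_\ell(\lambda)\to0\) as \(\ell\to\infty\). Since \(\E_Q\cR_n(f_\ell)\to Q(f_\ell)\), inequality \eqref{eq:entropy-inequality} shows that each limit point \(e\) of \(n^{-d}\E_Q\varphi_{B_n}\) satisfies
\begin{equation}
\label{eq:e-approx}
|e-Q(f_\ell)|\le\lambda^{-1}\bigl(\ent(Q)+c_\ell(\lambda)\bigr).
\end{equation}
Letting \(\ell\to\infty\) and then \(\lambda\to\infty\) shows that the limit \(e=e_{r,\eps}(Q)\) exists. It also shows that \(e_{r,\eps}\) is a uniform limit of continuous functions on each sublevel set of \(\ent\). Taking \(\lambda=2\) gives \(|e_{r,\eps}|\le\frac12\ent+C\). The lower bound for \(I_{r,\eps}\) and the compactness follow.

Define \(\Psi(\alpha):=\sup(F+e_{r,\eps}-\alpha\ent)\), the supremum being over laws of finite entropy. This convex function is finite for \(\alpha>1/2\), hence continuous at \(1\). Let \(p:=\lambda/(\lambda-1)\) with \(\lambda>4\), and let \(\Xi:=n^d(F(\cR_n)+\cR_n(f_\ell))\). H\"older's inequality gives
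\[
\begin{aligned}
\E_\Pi e^{\Xi+Y}&\le(\E_\Pi e^{p\Xi})^{1/p}(\E_\Pi e^{\lambda Y})^{1/\lambda},\\
\E_\Pi e^{\Xi-Y}&\ge(\E_\Pi e^{\Xi/p})^{p}(\E_\Pi e^{\lambda Y})^{-p/\lambda}.
\end{aligned}
\]
Apply Theorem~\ref{thm:poisson} and \eqref{eq:e-approx}, and let \(\ell\to\infty\). All limit points of \(n^{-d}\log\E_\Pi e^{n^dF(\cR_n)+\varphi_{B_n}}\) then lie between \(\Psi(p+1/\lambda)\) and \(\Psi(1-2/\lambda)\). Now let \(\lambda\to\infty\).
\end{proof}

\subsection{Removing the regularization}

The functions \(I_{r,\eps}\) increase as \(r\uparrow1\) and \(\eps\downarrow0\). Define
\[
I:=\sup_{0\le r<1,\ 0<\eps\le1}I_{r,\eps}.
\]
Its sublevel sets are compact and are contained in sublevel sets of \(\ent\).

\begin{proposition}
\label{prop:ldp-I}
Let \(P_n\) be \(P_{B_n}\) or, more generally, the law of the process with kernel \(K_n\) in Corollary~\ref{cor:universality}. For every \(F\in\cF^*\),
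\begin{equation}
\label{eq:laplace}
\lim_{n\to\infty}n^{-d}\log\E_{P_n}e^{n^dF(\cR_n)}=\sup_\cP(F-I).
\end{equation}
Under \(P_n\), the fields \(\cR_n\) satisfy the LDP with good rate function \(I\).
\end{proposition}

\begin{proof}
Theorem~\ref{thm:comparison}, applied with the original reference measure, gives
\begin{equation}
\label{eq:transfer}
\log\E_{P_n}e^{G_n}=\log\E_Pe^{G_n}+o(n^d)
\end{equation}
whenever the \(G_n\) are \(b\)-Lipschitz functions of \(\omega_{B_n}\) with \(b\) fixed.

First let \(F\in\cF\). By \eqref{eq:transfer}, Lemma~\ref{lem:sandwich} and Proposition~\ref{prop:regularized}, each limit point on the left of \eqref{eq:laplace} is within \(e^b(1-r+\eps)\rho\) of \(\sup(F-I_{r,\eps})\). These suprema decrease to \(\sup(F-I)\). Indeed, if \(c\) is less than their limit, then the sets \(\{F-I_{r,\eps}\ge c\}\) are nonempty, compact and nested, so they have a common point.

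Next let \(F\in\cF^*\), and obtain \(F^M\in\cF\) by truncating each \(f_j\). By Lemma~\ref{lem:truncation}, \(F^M\to F\) uniformly on sublevel sets of \(I\), and
\[
n^d|F(\cR_n)-F^M(\cR_n)|\le C\Theta_{n,M}.
\]
The density of \(P_{B_n}\) is at most \(e^{\rho n^d}\). Hence, for every \(k\ge1\),
\[
\E_Pe^{\lambda\Theta_{n,M}}\le\bigl(e^{\rho n^d}\E_\Pi e^{k\lambda\Theta_{n,M}}\bigr)^{1/k}.
\]
Also, \(\Theta_{n,M}\) is \((M+1)\)-Lipschitz, so \eqref{eq:transfer} applies to it. It follows that for every \(\delta>0\),
\[
\lim_{M\to\infty}\limsup_{n\to\infty}n^{-d}\log P_n(\Theta_{n,M}>\delta n^d)=-\infty .
\]
Since \(F\) and \(F^M\) are uniformly bounded, \eqref{eq:laplace} passes from \(F^M\) to \(F\).

It remains to deduce the LDP. Consider a basic neighborhood
\[
U=\{Q':\max_j|Q'(f_j)-Q(f_j)|<\delta\}
\]
of \(Q\), and let \(U'\) be the same set with \(\delta/2\) in place of \(\delta\). Choose \(\psi_U\in\cF^*\) with values in \([0,1]\), equal to \(0\) on \(U'\) and to \(1\) outside \(U\). Then
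\[
\E_{P_n}e^{-Mn^d\psi_U(\cR_n)}\le P_n(\cR_n\in U)+e^{-Mn^d}.
\]
Applying \eqref{eq:laplace} and letting \(M\to\infty\) gives the lower bound.

For the upper bound, let \(c<\inf_{\overline\Gamma}I\). Cover the compact set \(\{I\le c\}\) by finitely many sets \(U_j'\) with \(U_j\cap\Gamma=\varnothing\). The function \(F:=M(\min_j\psi_{U_j}-1)\le0\) equals \(0\) on \(\Gamma\) and \(-M\) on \(\{I\le c\}\). Thus \eqref{eq:laplace} gives
\[
\limsup_nn^{-d}\log P_n(\cR_n\in\Gamma)\le\max\{-M,-c\},
\]
and we let \(M\to\infty\).
\end{proof}

\section{Identification of the rate function}
\label{sec:identification}

The goal of this section is the equality \(I=h(\cdot|P)\). By Lemma~\ref{lem:sandwich},
\begin{equation}
\label{eq:H-split}
H(Q_A|P_A)=H(Q_A|\Pi_A)-\rho|A|-\E_Q\log D_A(1,0).
\end{equation}
This holds in \([0,\infty]\), because \(D_A(1,0)\le1\). Since also \(D_A(1,0)\le D_A(r,\eps)\), we obtain
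\begin{equation}
\label{eq:easy-half}
\liminf_{n\to\infty}n^{-d}H(Q_{B_n}|P_{B_n})\ge I(Q),\qquad Q\in\cP .
\end{equation}
For the reverse inequality we fix \(Q\) with \(I(Q)<\infty\). Then \(\ent(Q)<\infty\) and
\[
e_*:=\inf_{r,\eps}e_{r,\eps}(Q)>-\infty .
\]
We must show that
\begin{equation}
\label{eq:goal}
\liminf_{n\to\infty}n^{-d}\,\E_Q\log D_{B_n}(1,0)\ge e_* .
\end{equation}

\subsection{An entropy estimate for half-spaces}

By a half-space we mean one of the \(2d\) sets \(\{v\in\Z^d:\pm v_j>0\}\). The next lemma says that, given a half-space, \(Q\) cannot systematically place points where a function of small integral is very large.

\begin{lemma}
\label{lem:half-space}
There are numbers \(\gamma(M)\), depending only on \(Q\) and tending to \(0\) as \(M\to\infty\), with the following property. Let \(V\) be a half-space, and let \(g(x)\ge0\) be a measurable function of \(x\in\{0\}\times W\) and of \(\omega_V\). Then, for \(M\ge1\),
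\[
\E_Q\sum_{x\in\omega_{\{0\}}}\log(1+g(x))\le(1+M)\,\E_Q\int_{\{0\}\times W}g\dd\mu+\gamma(M).
\]
\end{lemma}

\begin{proof}
For \(A\subset V\), put \(s(A):=H(Q_{\{0\}\cup A}|\Pi_{\{0\}}\otimes Q_A)\). This quantity increases with \(A\). Choose a lexicographic order in which \(V\) precedes \(0\). For finite \(A\), the chain rule and stationarity give
\[
H(Q_{B_n}|\Pi_{B_n})\ge(n^d-O(n^{d-1}))\,s(A).
\]
Hence \(s(A)\le\ent(Q)\), and letting \(A\uparrow V\) gives \(s(V)\le\ent(Q)\). So \(Q_{\{0\}\cup V}\) has a density \(Z\) with respect to \(\nu:=\Pi_{\{0\}}\otimes Q_V\), and \(Z\log Z\) is \(\nu\)-integrable.

Put \(Y:=\sum_{x\in\omega_{\{0\}}}\log(1+g(x))\) and \(y:=\int g\dd\mu\). We may assume that \(\E_Qy=\E_\nu y\) is finite. Under \(\nu\), the cell \(0\) is Poisson and independent of \(\omega_V\). Thus \(\E_\nu Y\le\E_Qy\) and \(\E_\nu e^{Y-y}=1\). On \(\{Z\le M\}\) we have \(Z(Y-y)\le MY\). On \(\{Z>M\}\), Young's inequality gives
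\[
Z(Y-y)\le Z\log(MZ)+M^{-1}e^{Y-y}\le2Z\log Z+M^{-1}e^{Y-y}.
\]
Therefore
\[
\E_QY\le(1+M)\E_Qy+2\,\E_\nu[Z\log Z;\,Z>M]+M^{-1}.
\]
Let \(\gamma(M)\) be the maximum of the sum of the last two terms over the \(2d\) half-spaces.
\end{proof}

\subsection{Small eigenvalues in a block and in a large box}

Fix \(\eps\in(0,1]\), and recall the operators \(S_A\) of \eqref{eq:D-factor}. They satisfy \(0\le S_A\le\Id\) and \(\tr S_A\le\rho|A|\). Put
\[
R_A:=\Id-S_A,\qquad U_A(r):=-\log\det(\Id-rS_A),\qquad0\le r\le1 .
\]
For \(\delta\in(0,1/2)\), let \(m_A\) be the number of eigenvalues of \(R_A\) in \([0,\delta]\). The following deterministic inequality bounds the contribution of these eigenvalues in the blocks by the corresponding contribution in a larger box.

\begin{lemma}
\label{lem:small-eigenvalues}
Let a cube \(B\) be partitioned into cubes \(A_i\), and let \(0<s<t<\delta\). There are measurable functions \(g_i\ge0\) on \(E\), where \(g_i\) depends on \(\omega\) only through \(\omega_{A_i}\), such that
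\begin{equation}
\label{eq:g-mass}
\int_{E\setminus A_i}g_i\dd\mu\le\frac{2m_{A_i}}\eps
\end{equation}
and, with \(g(x):=\sum_{i:\,x\notin A_i}g_i(x)\) and \(m:=\sum_im_{A_i}\),
\begin{multline*}
\sum_i\bigl(U_{A_i}(1-s)-U_{A_i}(1-t)\bigr)\\
\le\frac{t\rho|B|}\delta+4m+U_B(1-s)-U_B(1-\delta)+\sum_{x\in\omega_B}\log(1+g(x)).
\end{multline*}
\end{lemma}

\begin{proof}
Abbreviate \(\omega_i:=\omega_{A_i}\).

\emph{Step 1: a quadratic-form bound.}
For \(T\ge0\), the minimum of \(\|h-y\|^2+\langle y,Ty\rangle\) over \(y\) is attained at \(y=(\Id+T)^{-1}h\). It equals \(\|h\|^2-\langle h,(\Id+T)^{-1}h\rangle\). Hence, for \(f\in L^2(A)\),
\begin{equation}
\label{eq:variational}
\langle f,R_Af\rangle=\langle f,(\Id-K)f\rangle
+\min_y\Bigl\{\|K^{1/2}f-y\|^2+\eps^{-1}\sum_{x\in\omega_A}|\langle k_x,y\rangle|^2\Bigr\}.
\end{equation}
Let \(f=\sum_if_i\) with \(f_i\in L^2(A_i)\), and let
\[
y_i(f):=(\Id+T_{\omega_i})^{-1}K^{1/2}f_i
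\]
be the minimizer for \(f_i\) in the block \(A_i\). Use \(y=\sum_iy_i(f)\) as a trial vector for \(A=B\). At each point \(x\), separate the term coming from the block of \(x\). This gives
\begin{equation}
\label{eq:form-bound}
\langle f,R_Bf\rangle\le q(f)+\frac2\eps\sum_{x\in\omega_B}\Bigl|\sum_{i:\,x\notin A_i}\langle k_x,y_i(f)\rangle\Bigr|^2,
\end{equation}
where \(q\) is the nonnegative quadratic form
\[
q(f):=\langle f,(\Id-K)f\rangle+\Bigl\|K^{1/2}f-\sum_iy_i(f)\Bigr\|^2
+\frac2\eps\sum_i\sum_{x\in\omega_i}|\langle k_x,y_i(f)\rangle|^2 .
\]

Suppose now that \(f\) is supported in a single block \(A_i\). Then \eqref{eq:variational} gives \(q(f)\le2\langle f,R_{A_i}f\rangle\). By \eqref{eq:features}, the function \(x\mapsto\langle k_x,y_i(f)\rangle\) is \(S^{\omega_i}f\). Outside \(A_i\), it agrees with \(-(\Id-S^{\omega_i})f\). Since \(0\le\Id-S^{\omega_i}\le\Id\), we get
\begin{equation}
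\label{eq:leak}
\int_{E\setminus A_i}|\langle k_x,y_i(f)\rangle|^2\dd\mu(x)
\le\|(\Id-S^{\omega_i})f\|^2\le\langle f,R_{A_i}f\rangle .
\end{equation}

\emph{Step 2: a determinant bound.}
Let \(v_{ik}\), \(1\le k\le m_{A_i}\), be orthonormal eigenvectors of \(R_{A_i}\) with eigenvalues \(\lambda_{ik}\le\delta\). Put
\[
e_{ik}:=\frac{v_{ik}}{\sqrt{s+\lambda_{ik}}},\qquad
g_i(x):=\frac2\eps\sum_k|\langle k_x,y_i(e_{ik})\rangle|^2 .
\]
The function \(g_i\) does not depend on the choice of eigenvectors, and it is measurable by the spectral calculus. Inequality \eqref{eq:leak} gives \eqref{eq:g-mass}.

Let \(\Gamma\) be the \(m\times m\) matrix of the form \(\langle f,(s\Id+R_B)f\rangle\) in the vectors \(e_{ik}\). By \eqref{eq:form-bound},
\[
\Gamma\le\Gamma_0+\sum_{x\in\omega_B}\Gamma_x .
\]
Here \(\Gamma_0\ge0\) is the matrix of \(s\|f\|^2+q(f)\), whose diagonal entries are at most \(2\). Each \(\Gamma_x\ge0\) has rank at most one and trace \(g(x)\). For positive semidefinite matrices, \(\det(\Id+X+X')\le\det(\Id+X)\det(\Id+X')\). Consequently,
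\[
\log\det\Gamma\le\log\det(\Id+\Gamma)\le2m+\sum_{x\in\omega_B}\log(1+g(x)).
\]

The vectors \(v_{ik}\) are orthonormal in \(L^2(B)\), since the blocks are disjoint. Let \(\nu_1,\dots,\nu_m\) be the eigenvalues of the compression of \(s\Id+R_B\) to their span. Then \(\det\Gamma=\prod_j\nu_j\big/\prod_{i,k}(s+\lambda_{ik})\). By the min--max principle,
\[
\sum_j\log\frac\delta{\nu_j}\le\tr\log_+\bigl(\delta(s\Id+R_B)^{-1}\bigr).
\]
Combining the last three relations, we obtain
\begin{equation}
\label{eq:eigen-bound}
\sum_{i,k}\log\frac\delta{s+\lambda_{ik}}
\le2m+\tr\log_+\bigl(\delta(s\Id+R_B)^{-1}\bigr)+\sum_{x\in\omega_B}\log(1+g(x)).
\end{equation}

\emph{Step 3: scalar inequalities.}
Let \(\sigma\) be an eigenvalue of \(S_A\), and put \(\lambda:=1-\sigma\). Its contribution to \(U_A(1-s)\) is \(-\log(\lambda+s\sigma)\). Since \(\lambda+\delta\sigma\ge\delta\),
\[
\log_+\frac\delta{s+\lambda}\le\log\frac{\lambda+\delta\sigma}{\lambda+s\sigma}.
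\]
So the trace in \eqref{eq:eigen-bound} is at most \(U_B(1-s)-U_B(1-\delta)\). On the other hand,
\[
\log\frac{\lambda+t\sigma}{\lambda+s\sigma}\le
\begin{cases}
t\sigma/\delta,&\lambda>\delta,\\[1mm]
\log4+\log\dfrac\delta{s+\lambda},&\lambda\le\delta,
\end{cases}
\]
where the second case uses \(\sigma\ge1/2\). Sum this over the eigenvalues of all the \(S_{A_i}\). The lemma follows from \eqref{eq:eigen-bound}, the bound \(\sum_i\tr S_{A_i}\le\rho|B|\), and \(2+\log4\le4\).
\end{proof}

\subsection{Interchange of limits}

We remove the parameter \(r\) first and then the parameter \(\eps\).

\begin{proposition}
\label{prop:remove-r}
For each \(\eps\in(0,1]\),
\[
\liminf_{n\to\infty}n^{-d}\,\E_Q\log D_{B_n}(1,\eps)\ge e_* .
\]
\end{proposition}

\begin{proof}
Put \(u_n(r):=n^{-d}\E_QU_{B_n}(r)\). By \eqref{eq:D-factor}, for \(r<1\),
\[
u_n(r)\longrightarrow u(r):=e_{0,\eps}(Q)-e_{r,\eps}(Q).
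\]
The function \(u\) is nondecreasing, and \(u_*:=u(1-)\le e_{0,\eps}(Q)-e_*<\infty\). It suffices to prove that \(\limsup_nu_n(1)\le u_*\).

Apply Lemma~\ref{lem:small-eigenvalues} to \(B=B_{Nn}\), partitioned into translates \(A_i\) of \(B_n\). We have \(Q_B\ll\Pi_B\), and the functions \(D_A\) are shift covariant. Hence \(\E_QU_{A_i}(r)=n^du_n(r)\). An eigenvalue \(\lambda\le\delta\) of \(R_A\) contributes at least \(\log(1/(2\delta))\) to \(U_A(1-\delta)\). Therefore
\begin{equation}
\label{eq:m-bound}
\frac{\E_Qm}{|B|}\le\frac{u_n(1-\delta)}{\log(1/(2\delta))}.
\end{equation}

Let \(x\) lie in the cell of a site \(v\in B\). Each cube \(A_i\) not containing \(v\) is contained in \(v+V\) for some half-space \(V\), and we assign it to one such \(V\). This writes \(g=\sum_Vg^V\), where, on the cell of \(v\), the function \(g^V\) depends only on \(\omega_{v+V}\). Also, \(\log(1+g)\le\sum_V\log(1+g^V)\). Apply Lemma~\ref{lem:half-space} to each \(v\) and \(V\), and use \eqref{eq:g-mass}. The result is
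\[
\E_Q\sum_{x\in\omega_B}\log(1+g(x))\le\frac{2(1+M)}\eps\,\E_Qm+2d\,|B|\,\gamma(M).
\]

Now take expectations in Lemma~\ref{lem:small-eigenvalues}, divide by \(|B|\), and let \(N\to\infty\). Put \(C_M:=4+2(1+M)/\eps\). Using \eqref{eq:m-bound} and \(u(1-s)\le u_*\), we get
\[
u_n(1-s)-u_n(1-t)\le\frac{t\rho}\delta+\frac{C_Mu_n(1-\delta)}{\log(1/(2\delta))}+u_*-u(1-\delta)+2d\,\gamma(M).
\]
The right side does not involve \(s\), so we may let \(s\downarrow0\) by monotone convergence. Letting \(n\to\infty\) and then \(t\downarrow0\) gives
\[
\limsup_{n\to\infty}u_n(1)-u_*\le\frac{C_Mu_*}{\log(1/(2\delta))}+u_*-u(1-\delta)+2d\,\gamma(M).
\]
Finally let \(\delta\downarrow0\) and then \(M\to\infty\).
\end{proof}

\begin{proposition}
\label{prop:identification}
For every \(Q\in\cP\), we have \(n^{-d}H(Q_{B_n}|P_{B_n})\to I(Q)\).
\end{proposition}

\begin{proof}
By \eqref{eq:H-split} and \eqref{eq:easy-half}, we may assume that \(I(Q)<\infty\), and we need only prove \eqref{eq:goal}. Put \(e_0:=\lim_{\eps\downarrow0}e_{0,\eps}(Q)\), so that \(e_0\ge e_*>-\infty\).

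Since \(D_A(0,\eps)=\det(\eps\Id+K[\omega_A])\), Fischer's inequality gives
\[
D_{B_{Nn}}(0,\eps)\le\prod_iD_{A_i}(0,\eps)
\]
for the partition of \(B_{Nn}\) into translates \(A_i\) of \(B_n\). Take logarithms and expectations, let \(N\to\infty\), and then let \(\eps\downarrow0\). This yields
\[
n^{-d}\,\E_Q\log D_{B_n}(0,0)\ge e_0\qquad\text{for every }n .
\]
In particular, \(K[\omega_A]\) is \(Q\)-almost surely invertible for \(A=B_n\). By \eqref{eq:L-bounds},
\[
\frac{D_A(r,\eps)}{D_A(r,0)}=\det\bigl(\Id+\eps L_A[\omega_A]^{-1}\bigr)
\le\det\bigl(\Id+\eps K[\omega_A]^{-1}\bigr)=\frac{D_A(0,\eps)}{D_A(0,0)}.
\]
Letting \(r\uparrow1\), we find
\[
\log D_A(1,0)\ge\log D_A(1,\eps)+\log D_A(0,0)-\log D_A(0,\eps).
\]
By Proposition~\ref{prop:remove-r}, the left side of \eqref{eq:goal} is therefore at least \(e_*+e_0-e_{0,\eps}(Q)\). Let \(\eps\downarrow0\).
\end{proof}

\subsection{Completion of the main theorems}

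\begin{proof}[Proof of Theorems~\ref{thm:entropy} and~\ref{thm:ldp} and Corollary~\ref{cor:universality}]
Proposition~\ref{prop:identification} shows that \(h(\cdot|P)\) exists and equals \(I\). Its sublevel sets are thus compact, and Proposition~\ref{prop:ldp-I} gives both large deviations statements. The relative entropy of a mixture of two laws differs from the average of their relative entropies by at most \(\log2\). Hence \(h(\cdot|P)\) is affine. Clearly \(h(P|P)=0\).

Suppose that \(h(Q|P)=0\). Let \(f\) be bounded and local, and put \(G:=n^d\cR_n(f)\). This function is \(b\)-Lipschitz with \(b\) independent of \(n\). By \eqref{eq:laplace}, for \(\lambda>0\),
\[
\lambda Q(f)\le\lim_{n\to\infty}n^{-d}\log\E_Pe^{\lambda G}.
\]
Let \(\cA\) be an \(\ell\)-partition of \(B_n\). By Theorem~\ref{thm:comparison} and Lemma~\ref{lem:blocks}, replacing \(K_{B_n}\) by \(K^\cA\) changes \(\log\E e^{\lambda G}\) by at most \((e^{b\lambda}-1)\eta(\ell)n^d\).

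Under \(K^\cA\) the blocks are independent, and changing one block changes \(G\) by at most a constant depending on \(f\) and \(\ell\). The mean of \(G\) is at most \(n^d(P(f)+C/\ell)\), with \(C\) depending only on \(f\) and \(d\). The Azuma--Hoeffding inequality now gives
\[
\lambda Q(f)\le\lambda\bigl(P(f)+C/\ell\bigr)+C_\ell\lambda^2+(e^{b\lambda}-1)\eta(\ell).
\]
Divide by \(\lambda\), let \(\lambda\downarrow0\), and then let \(\ell\to\infty\). We obtain \(Q(f)\le P(f)\). The same holds for \(-f\), so \(Q=P\).
\end{proof}

\section{Local observables and Hardy--Szeg\H{o} zeros}
\label{sec:consequences}

This last section derives the remaining statements of the introduction. We return to the original reference measure.

\subsection{Local observables}

\begin{proof}[Proof of Corollary~\ref{cor:observables}]
By contraction, \(\cR_n(f)\) satisfies the LDP with good rate function \(J_f\). Theorem~\ref{thm:entropy} shows that \(J_f\) is convex and vanishes only at \(P(f)\). For finite \(A\) and \(\lambda>0\),
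\begin{equation}
\label{eq:count-moment}
\E_Pe^{\lambda|\omega_A|}=\det\bigl(\Id+(e^\lambda-1)K_A\bigr)\le\exp\bigl((e^\lambda-1)\rho|A|\bigr).
\end{equation}
The difference between \(\sum_{u\in B_n}f\circ\tau_u\) and \(n^d\cR_n(f)\) is at most \(C(n^{d-1}+|\omega_\partial|)\), for a set \(\partial\) of \(O(n^{d-1})\) sites. By \eqref{eq:count-moment}, the two averages are exponentially equivalent, so they satisfy the same LDP \cite[Theorem~4.2.13]{DZ}. Inequality \eqref{eq:count-moment} also verifies the moment condition in Varadhan's lemma \cite[Theorem~4.3.1]{DZ}, which gives the variational formula.
\end{proof}

\subsection{Conditioning on a window count}

\begin{proof}[Proof of Corollary~\ref{cor:conditioning}]
Let \(K\) be the compression of \(K_{\mathbb H}\) to the strip. We may assume that \(c:=e^\theta-1\ne0\). Put
\[
\phi(t):=\frac{e^\theta t}{1+ct}=\frac{e^\theta}c\Bigl(1-\frac1{1+ct}\Bigr).
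\]
Following \cite[Section~2]{AFH1}, write \(K=\mathsf A^*\mathsf A\), where \(\mathsf A\) maps into \(L^2(0,\infty)\) and \(\mathsf A^*\) has kernel \(\sqrt{\xi/\pi}\,e^{i\xi z}\). On the full strip, Plancherel's theorem shows that \(\mathsf A\mathsf A^*\) is multiplication by \(r_a\). Hence
\[
\phi(K)=\mathsf A^*\,\frac{e^\theta}{1+c\,r_a}\,\mathsf A=K^\theta .
\]
So \(K^\theta\) satisfies (H). Integrating the diagonal of \eqref{eq:tilted-kernel} over \([1,a]\) shows that \(P^\theta\) has \(\Lambda_a'(\theta)=x\) points per unit length.

Write \(B:=B_n\), and let \(P_n^\theta\) be \(P_B\) tilted by \(e^{\theta N_a(n)}\). Its generating functional shows that it is determinantal with kernel \(\phi(K_B)\). By the Schur complement formula, the compression of \((\Id+cK)^{-1}\) to \(B\) is \((\Id+cK_B-X)^{-1}\), where
\[
X:=c^2\,\one_BK\one_{B^c}(\Id+cK_{B^c})^{-1}\one_{B^c}K\one_B .
\]
All these inverses have norm at most \(\max\{1,e^{-\theta}\}\). With \(\kappa_v\) as in the proof of Lemma~\ref{lem:blocks}, it follows that
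\[
\|\phi(K_B)-(K^\theta)_B\|_1\le C\|\one_BK\one_{B^c}\|_{\mathrm{HS}}^2
=C\sum_v\kappa_v\min\{n,|v|\}=o(n).
\]
By Corollary~\ref{cor:universality}, under \(P_n^\theta\) the fields \(\cR_n\) satisfy the LDP with rate function \(h(\cdot|P^\theta)\).

We now compute \(\lim_nn^{-1}\log\E_{P_n^\theta}e^{nF(\cR_n)}\), for \(F\in\cF^*\), in two ways. By \eqref{eq:laplace} it equals \(\sup(F-h(\cdot|P^\theta))\). On the other hand, \(N_a(n)=n\cR_n(|\omega_{\{0\}}|)\) almost surely. Theorem~\ref{thm:ldp}, Varadhan's lemma and \eqref{eq:count-moment} therefore show that the limit equals \(\sup(F-I^\theta)\), where
\[
I^\theta(Q):=h(Q|P)-\theta\,Q(|\omega_{\{0\}}|)+\Lambda_a(\theta).
\]
Both \(h(\cdot|P^\theta)\) and \(I^\theta\) are lower semicontinuous, and taking \(F=0\) shows that \(I^\theta\ge0\). Now take \(F=-M\psi_U\) as in the proof of Proposition~\ref{prop:ldp-I}, let \(M\to\infty\), and shrink \(U\). This gives \(I^\theta=h(\cdot|P^\theta)\). Since \(J_a(x)=\theta x-\Lambda_a(\theta)\), the stated identity follows. Theorem~\ref{thm:entropy}, applied to \(P^\theta\), gives uniqueness of the minimizer.

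Let \(\mathcal E_n\) be the conditioning event. In both cases \(\theta N_a(n)\ge\theta xn\) on \(\mathcal E_n\). Hence
\[
\begin{aligned}
P(\{\cR_n\notin U\}\cap\mathcal E_n)
&\le e^{-\theta xn}\,\E_Pe^{\theta N_a(n)}\,P_n^\theta(\cR_n\notin U)\\
&=e^{-nJ_a(x)+o(n)}P_n^\theta(\cR_n\notin U).
\end{aligned}
\]
The last probability is exponentially small, because the good rate function \(h(\cdot|P^\theta)\) vanishes only at \(P^\theta\). Finally, \(P(\mathcal E_n)\ge e^{-nJ_a(x)-o(n)}\), by the LDP for \(N_a(n)/n\) and the continuity of \(J_a\) at \(x\).
\end{proof}

\subsection{The disk model}

\begin{proof}[Verification of Example~\ref{ex:disk}]
By \cite{PV}, the zeros are determinantal with kernel \(\pi^{-1}(1-z\overline{z'})^{-2}\). In the coordinate \(w\), this kernel becomes
\[
K_n(w,w')=-\frac{\pi}{n^2\sin^2\bigl(\pi(w-\overline{w'})/n\bigr)}
=\sum_{j\in\Z}K_{\mathbb H}(w+jn,w').
\]
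The term \(j=0\) is \(K_{B_n}\). Up to translation, the terms \(j=\pm1\) are the off-diagonal blocks of \(K_{B_{2n}}\) for its partition into two halves. Their trace norms are \(o(n)\) by Lemma~\ref{lem:blocks}.

For \(|j|\ge2\), expand \((jn+w-\overline{w'})^{-2}\) in powers of \(w-n/2\) and \(\overline{w'}-n/2\). Both have modulus at most \(2n/3\) when \(n\) is large. This writes the \(j\)th term as a sum of rank-one kernels of total trace norm at most
\[
\frac{(a-1)n}{\pi j^2n^2}\sum_{k\ge0}(k+1)\Bigl(\frac23\Bigr)^k .
\]
Summing over \(j\) gives \(\|K_n-K_{B_n}\|_1=o(n)\), and Corollary~\ref{cor:universality} applies.
\end{proof}

\end{document}
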